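\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ov}{\overline}
\newcommand{\hOm}{\widehat\Omega}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\out}{Out}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\wre}{wr}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GamL}{\Gamma L}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\Sz}{Sz}

\newtheorem{coro}{Corollary}[section]
\newtheorem{lemma}[coro]{Lemma}
\newtheorem{teor}[coro]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[coro]{Definition}
\newtheorem{exem}[coro]{Example}

\title[Regular subgroups and Cayley numbers]{Regular subgroups of 2-closed permutation groups and the determination of the Cayley numbers}
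\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A natural number $n$ is a Cayley number if every vertex-transitive graph on $n$ vertices is a Cayley graph. We complete the determination of the Cayley numbers, a problem posed by Maru\v si\v c in 1983. The case that remained open is that of a square-free $n$ with at least four prime factors. We prove that a square-free $n$ is a Cayley number if and only if none of its divisors lies in one of five explicit families or in the known list of orders of vertex-primitive non-Cayley graphs. In that case every transitive 2-closed group of degree $n$ has a regular subgroup. It follows that the number of Cayley numbers up to $x$ is asymptotic to $2e^{-\gamma}x/\log\log\log x$.
\end{abstract}

\maketitle

\section{Introduction}

Whether a finite transitive permutation group has a regular subgroup is a basic question in algebraic graph theory, since a graph is a Cayley graph exactly when its automorphism group has such a subgroup. Much is known for primitive and quasiprimitive groups. Li~\cite{li} found the primitive groups with an abelian regular subgroup, and Li and Seress~\cite{ls05} found those with a regular subgroup of square-free order. Liebeck, Praeger and Saxl~\cite{lps10} determined the regular subgroups of the almost simple primitive groups. Daldegan and Schneider~\cite{ds} described transitive, and in particular regular, nonabelian characteristically simple subgroups of quasiprimitive groups. Far less is known about groups that have intransitive normal subgroups.

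This paper concerns a problem in which such groups cannot be avoided. A natural number $n$ is a \textbf{Cayley number} if every vertex-transitive graph on $n$ vertices is a Cayley graph. In 1983 Maru\v si\v c~\cite{mar83} asked for the determination of the Cayley numbers. Taking disjoint unions shows that each divisor of a Cayley number is a Cayley number. McKay and Praeger~\cite{mp94,mp96}, building on~\cite{mar85}, proved that the Cayley numbers which are not square-free are $12$ and the squares and cubes of primes. Products of two primes were settled in a series of papers; see~\cite{ms,mp96}. Products of three primes were settled in~\cite{milp,gp,hip,ser,ip}. Dobson~\cite{dob00,dob08} obtained regular subgroups from soluble transitive ones under arithmetical hypotheses, and Dobson and Spiga~\cite{dobsp} constructed Cayley numbers with arbitrarily many prime factors. The recent theorem of Su and Xia~\cite{sx} that almost all vertex-transitive graphs are Cayley graphs does not say at which orders the exceptions occur.

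We solve Maru\v si\v c's problem for all square-free numbers. A permutation group is \textbf{simply primitive} if it is primitive but not 2-transitive.

\begin{defi}\label{adm}
A natural number is \textbf{admissible} if it is square-free and has no divisor in the following families, where $p$, $q$, $r$ are primes and $k$ is a prime power.
\begin{enumerate}
\item[(F1)] $pq$, where $p^2\mid q-1$.
\item[(F2)] $pqr$, where $p\mid q-1$ and $q\mid r-1$.
\item[(F3)] $r(k+1)$, where $r$ is odd and $r\mid k-1$.
\item[(F4)] $r(k^2+1)$, where $k$ is an odd power of $2$ and $r\mid k-1$.
\item[(F5)] $rp(p-1)/2$, where $p\equiv 3\pmod 4$, $r$ is odd and $r\mid p+1$.
\item[(F6)] The degree of a simply primitive almost simple group whose socle, as a permutation group, does not appear in Table~\ref{tab}.
\end{enumerate}
\end{defi}

\begin{table}[h]
$$
\begin{array}{|c|c|c|c|c|}
\hline
 & T & p & \mbox{degree} & \mbox{point stabilizer}\\
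\hline\hline
1 & A_p & p\geq 7,\ p\equiv 3\ (\mathrm{mod}\ 4) & p(p-1)/2 & S_{p-2}\\ \hline
2 & \PSL_2(p) & p\geq 7,\ p\equiv 3\ (\mathrm{mod}\ 4) & p(p-1)/2 & \mbox{of order }p+1\\ \hline
3 & M_{11} & 11 & 55 & 3^2{:}SD_{16}\\ \hline
4 & M_{23} & 23 & 253 & \PSL_3(4).2\mbox{ or }2^4{:}A_7\\ \hline
5 & \PSL_2(29) & 29 & 203 & A_5\\ \hline
6 & \PSL_5(2) & 31 & 155 & 2^6{:}(S_3\times\PSL_3(2))\\ \hline
\end{array}
$$
\caption{Table for (F6); $p$ is the largest prime dividing the degree}\label{tab}
\end{table}

The square-free members of (F6) are already known. Li and Seress listed the primitive groups of square-free degree in~\cite{ls03}, and the resulting orders of vertex-primitive non-Cayley graphs in~\cite{ls05}. We do not reproduce their lists.

The \textbf{2-closure} $G^{(2)}$ of $G\leq\sym(\Omega)$ is the largest subgroup of $\sym(\Omega)$ with the same orbits as $G$ on $\Omega\times\Omega$. The group $G$ is \textbf{2-closed} if $G=G^{(2)}$. Automorphism groups of graphs and digraphs are 2-closed.

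\begin{teor}\label{regular}
If $G$ is a transitive permutation group of admissible degree, then $G^{(2)}$ contains a regular subgroup.
\end{teor}

Each of the six families gives rise to non-Cayley graphs, and so Theorem~\ref{regular} yields the answer to Maru\v si\v c's problem.

\begin{teor}\label{main}
A natural number is a Cayley number if and only if it is admissible, or equal to $12$, or the square or the cube of a prime.
\end{teor}

Members of all the families except (F4) occur in the work on two and three primes cited above. The main content of Theorem~\ref{main} is that no other obstruction appears, however many primes divide $n$. We also find that, for square-free orders, directed graphs give no further obstruction. The version of the problem for 2-closed groups was considered by Xu~\cite{xu}.

\begin{coro}\label{cor1}
For a square-free number $n$, the following are equivalent.
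\begin{enumerate}
\item Every vertex-transitive graph on $n$ vertices is a Cayley graph.
\item Every vertex-transitive digraph on $n$ vertices is a Cayley digraph.
\item Every transitive 2-closed group of degree $n$ has a regular subgroup.
\end{enumerate}
\end{coro}

Theorem~\ref{main} is explicit enough to count the Cayley numbers. Let $\gamma$ be Euler's constant.

\begin{coro}\label{cor2}
As $x\to\infty$, the number of Cayley numbers not exceeding $x$ is
$$
(2e^{-\gamma}+o(1))\,\frac{x}{\log\log\log x}.
$$
\end{coro}

By a theorem of Erd\H os~\cite{erd}, this is asymptotically twice the number of $n\leq x$ for which every group of order $n$ is cyclic.

The difficulty in proving Theorem~\ref{regular} by induction is that a regular subgroup of the 2-closure of a quotient action need not lift. We therefore work with a finer closure, which retains enough information about the blocks that have been factored out. The proof depends on the classification of finite simple groups.

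The facts that we need about simple groups and about this closure are proved in Sections~\ref{sect:simple} and~\ref{sect:closure}. Section~\ref{sect:examples} exhibits non-Cayley graphs for the six families. Theorem~\ref{regular} is proved in Section~\ref{sect:regular}, and the remaining statements in Section~\ref{sect:final}.

\section{Subgroups of square-free index in simple groups}\label{sect:simple}

All groups and sets on which they act are finite. We write $G^\Delta$ for the group induced by $G$ on an invariant set $\Delta$. We use Dickson's list of the subgroups of $\PSL_2(k)$~\cite[II.8.27]{hup} and the list of 2-transitive groups~\cite[Chapter~7]{cam}. The following is part of the classification in~\cite{ls05}; it is also contained in~\cite[Theorem~1.1]{lps10}.

\begin{teor}\label{ls}
Let $Y$ be an insoluble simply primitive group of square-free degree that contains a regular subgroup. Then $Y$ is almost simple and $\soc(Y)$ appears in Table~\ref{tab}.
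\end{teor}

\begin{lemma}\label{incl}
Let $Y$ be as in Theorem~\ref{ls}, and let $T\neq\soc(Y)$ be a transitive nonabelian simple subgroup of $Y$. Then $Y$ is a subgroup of $S_p$ acting on 2-subsets, and $T$ is $\PSL_2(11)$, $M_{11}$, $M_{23}$, or $\PSL_d(k)$ with $d\geq3$, in a 2-transitive action of degree $p$. In the first three cases $T$ appears in Table~\ref{tab}.
\end{lemma}
\begin{proof}
Since $Y/\soc(Y)$ is soluble, $T<\soc(Y)$. Also $p$ divides $|T|$. The groups in rows 2, 4, 5 and 6 have no proper insoluble subgroup of order divisible by $p$. Hence row 1 or 3 applies, and $T$ is a 2-transitive subgroup of $A_p$. The list of such groups gives the result; the case $T=\PSL_2(k)$ with $p=k+1$ is excluded because $7\leq p\equiv3\pmod4$.
\end{proof}

\begin{lemma}\label{numbers}
Let $n$ be admissible.
\begin{enumerate}
\item If $c\geq5$ and $\binom c2$ divides $n$, then $c$ is a prime and $c\equiv3\pmod4$.
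\item None of $10$, $15$, $26$, $57$, $66$, $77$, $1015$, $1085$ divides $n$.
\item If $d\geq3$, $k$ is a prime power and $(d,k)\neq(3,2)$, then $n$ is not divisible by $(k^d-1)(k^{d-1}-1)/(k-1)^2$.
\item If a degree in Table~\ref{tab} divides $n$, then $n$ is odd.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) and (3), apply (F6) to $A_c$ on 2-subsets and to $\aut(\PSL_d(k))$ on incident point--hyperplane pairs. Part (1) excludes $15$ and $66$, and (F1) excludes $10$, $26$ and $57$. The other numbers in (2) lie in (F6): they are the degrees of $M_{22}$ on hexads, of $\PGL_2(29)$ on the cosets of $S_4$, and of $\aut(\PSL_5(2))$ on incident line--plane pairs. Finally, each degree in the table is divisible by $p$ and by an odd prime divisor of $p-1$, so (4) follows from (F2).
\end{proof}

\begin{lemma}\label{prim}
Let $T$ be a nonabelian simple group. A primitive action of $T$ of admissible degree either appears in Table~\ref{tab} or is one of the following 2-transitive actions:
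\begin{enumerate}
\item $A_c$ of degree $c$, or $\PSL_d(k)$ of degree $(k^d-1)/(k-1)$;
\item $\PSU_3(k)$ of degree $k^3+1$, or $\Sz(k)$ of degree $k^2+1$;
\item $\PSL_2(11)$, $M_{11}$, $M_{22}$, $M_{23}$, of degree $11$, $11$, $22$, $23$, respectively.
\end{enumerate}
Moreover, the product of the indices of two proper subgroups of $T$ is never admissible.
\end{lemma}
\begin{proof}
By (F6), an action outside the table is 2-transitive. The 2-transitive simple groups that are not listed have degree $15$ or degree divisible by $4$. For the last claim we may take both subgroups to be maximal, with distinct admissible indices. By inspection, either $T=A_5$ and the indices are $5$ and $6$, or $T$ occurs in the table and both indices are divisible by $p$. In neither case is the product admissible.
\end{proof}

\begin{lemma}\label{rows}
Let $T$ be a permutation group in Table~\ref{tab}, with point stabilizer $M$. Then the normalizer of a Sylow $p$-subgroup of $T$ is transitive, and no proper subgroup of $M$ has admissible index in $T$.
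\end{lemma}
\begin{proof}
In row 1 the normalizer is the 2-homogeneous group of order $p(p-1)/2$. In the other rows the degree is coprime to $|M|$ and divides the order of the normalizer. This gives the first claim.

Suppose that $H<M$ and that $m=|T:H|$ is admissible. Then $j=|M:H|$ is odd. In row 1, $j$ is divisible by the degree of a primitive action of $A_{p-2}$, which must be $p-2$ by Lemma~\ref{prim}; thus $\binom{p-1}2\mid m$. In row 2, $m$ has a divisor in (F5). In row 4, $M$ has no subgroup of index $5$; so either $3\mid j$ and $m$ has a divisor in (F5), or $7\mid j$ and $77\mid m$. In rows 3, 5 and 6, $m$ is divisible by $15$, $1015$ or $1085$. Each of these is impossible.
\end{proof}

We can now describe all the transitive actions of admissible degree.

\begin{lemma}\label{types}
Let $n$ be admissible, and let $T$ be a nonabelian simple transitive group of degree $m$ dividing $n$, with point stabilizer $H$. Then $T$ has one of the following types.
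\begin{enumerate}
\item[{\sc Sy}:] The normalizer of some nontrivial Sylow subgroup of $T$ is transitive.
\item[{\sc Ve}:] $T=\PSL_d(k)$ with $d\geq3$, and the points are the orbits of a subgroup of $\F_k^*$ on the nonzero vectors of the natural module or its dual.
\item[{\sc Wr}:] There is a maximal subgroup $M\geq H$ such that $T$ is transitive on the ordered pairs of points lying in different blocks of the block system defined by $M$. Further, the $\aut(T)$-conjugates of $H$ form one $T$-class, or they form two $T$-classes and $n/m$ is odd.
\end{enumerate}
In types {\sc Ve} and {\sc Wr}, $H$ lies in a unique maximal subgroup of $T$.
\end{lemma}
\begin{proof}
In type {\sc Wr}, a block that is not contained in a block defined by $M$ contains more than half of the points. In type {\sc Ve}, up to duality, $H$ contains all the elations with some center $P$ and is transitive on the other projective points. So an overgroup of $H$ that moves $P$ contains all the elations, and equals $T$. This proves the last assertion.

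Let $M\geq H$ be a maximal subgroup of $T$, and set $j=|M:H|$. If the action on the cosets of $M$ is in Table~\ref{tab}, then Lemma~\ref{rows} gives type {\sc Sy}. So suppose that it is one of the 2-transitive actions in Lemma~\ref{prim}. If $H=M$, then $\PSL_d(k)$ with $d\geq3$ has type {\sc Ve}, and $\PSL_2(11)$ of degree $11$ has type {\sc Sy}. The other groups have type {\sc Wr}: two classes occur only for $A_6$, where $m$ is even. From now on let $j>1$. We use Lemma~\ref{numbers} throughout.

\medskip
\noindent\textbf{$\boldsymbol T$ is $\boldsymbol{A_c}$ of degree $\boldsymbol c$:}
If $c=5$, then $10$ or $15$ divides $m$. If $c\geq6$, then Lemma~\ref{prim} applied to $A_{c-1}$ leaves three possibilities: $c-1\mid j$; or $c=6$ and $6\mid j$; or $4\mid c$. As $m$ is square-free, the first holds. Then $c$ is a prime congruent to $3$ modulo $4$ and $m$ is even, contrary to Lemma~\ref{numbers}(4).

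\medskip
\noindent\textbf{$\boldsymbol M$ is a Borel subgroup of $\boldsymbol{\PSL_2(k)}$, $\boldsymbol{\PSU_3(k)}$ or $\boldsymbol{\Sz(k)}$:}
Here $M=U\rtimes C$, where $U$ is unipotent and $C$ is irreducible on $U/\Phi(U)$. The order of $C$ divides $k-1$, $k^2-1$, $k-1$, respectively. A prime divisor of $|M:UH|$ divides $|C|$ but not $|T:M|$, so it is an odd divisor of $k-1$. This is excluded by (F3) and (F4), and hence $M=UH$. Now $(H\cap U)\Phi(U)$ is a proper subgroup of $U$ that is normal in $M$. Thus $H\cap U\leq\Phi(U)$, and $|U:\Phi(U)|$ divides $m$. It follows that $T=\PSL_2(k)$ with $k\geq5$ prime and that $\binom{k+1}2\mid m$, which is impossible.

\medskip
\noindent\textbf{$\boldsymbol T$ is as in Lemma~\ref{prim}(3):}
For $M_{22}$ and $M_{23}$, Lemma~\ref{prim} applied to $M$ gives $21\mid j$ and $22\mid j$, respectively. Then $m$ is divisible by $77$ or by the member $2\cdot11\cdot23$ of (F2). For the other two groups, $j$ is not divisible by $6$, $10$ or $15$. This leaves $(T,H)=(\PSL_2(11),A_4)$, which has type {\sc Sy} by Lemma~\ref{rows}, and $(T,H)=(M_{11},A_6)$. The latter has permutation character $1+10+11$, hence subdegrees $1$, $1$, $20$, and so it has type {\sc Wr}.

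\medskip
\noindent\textbf{$\boldsymbol T$ is $\boldsymbol{\PSL_d(k)}$ with $\boldsymbol{d\geq3}$:}
Up to duality, $M$ is the stabilizer of a 1-space $P$ of the natural module $W$. Let $Q\cong\mathrm{Hom}(W/P,P)$ be the group of elations with center $P$. Let $L$ be the image in $T$ of the stabilizer in $\SL(W)$ of a nonzero vector of $P$, so that $L/Q\cong\SL_{d-1}(k)$. Use bars for images under $M\to\PGL(W/P)$, and let $D$ be the kernel of this map. Note that $D/Q$ is central in $M/Q$. If $L\leq H$, then we have type {\sc Ve}. If $(d,k,m)=(3,2,21)$, then we have type {\sc Sy}. We claim that in all other cases
\begin{equation}\label{plane}
\begin{array}{c}
d=3,\quad k\mbox{ is prime},\quad 3\nmid k-1,\quad n/m\mbox{ is odd},\quad D\leq H,\quad\mbox{and}\\
\mbox{a Borel subgroup of $\PGL_2(k)$ is transitive on the cosets of $\ov H$.}
\end{array}
\end{equation}

If $(d,k)=(3,2)$, then $m=14$, since $42$ lies in (F2). If $(d,k)=(3,3)$, then $n$ is odd, since $26\nmid n$, and so $j=3$. In both cases \eqref{plane} holds. So we may assume that $L/Q$ is quasisimple.

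The index $|Q:H\cap Q|$ divides $m$. If it is not $1$, then it is prime, and $H\cap Q$ contains a unique $\F_k$-hyperplane of $Q$. Then $H$ fixes a 1-space of $W/P$, contrary to Lemma~\ref{numbers}(3). Thus $Q\leq H$. Since $L/Q$ is perfect and $L\not\leq H$, we have $\ov L\not\leq\ov H$. Let $j_0$ be the index of a maximal subgroup of $\ov L$ containing $\ov H\cap\ov L$. Then $j_0$ divides $|\ov M:\ov H|$, and $j_0\neq(k^{d-1}-1)/(k-1)$.

Apply Lemma~\ref{prim} to $\ov L=\PSL_{d-1}(k)$, taking account of the exceptional isomorphisms. The possibilities with
$$
(d,k)=(3,4),\ (3,7),\ (3,9),\ (3,11),\ (4,2),\ (6,2)
$$
make $m$ divisible by $9$, $57$, $26$, $77$, $15$, $9$, respectively. In those that remain, $d=3$, $k$ is prime, and either $k=j_0=5$ or the action of degree $j_0$ is in row 2 or 5 of Table~\ref{tab}. Therefore $n$ is odd, and the odd part of $k-1$ divides $j_0$. As $(k^2+k+1)j_0$ is square-free, $3\nmid k-1$. The index $|D:H\cap D|$ is an odd divisor of $k-1$ coprime to $j_0$, so $D\leq H$. Finally, Lemma~\ref{rows} and the case $c=5$ above show that $j=|\ov L:\ov H\cap\ov L|=j_0$ and that a Borel subgroup is transitive. This proves \eqref{plane}.

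Now $T=\PGL_3(k)$, and $D$ consists of all the perspectivities with center $P$. For a projective point $P'\neq P$, the group $D_{P'}$ induces a Borel subgroup of $\PGL(W/P')$. By \eqref{plane}, $H_{P'}$ is transitive on the block corresponding to $P'$. Since $Q\leq H$ and $\ov H$ is transitive on the lines through $P$, the group $H$ is transitive on the choices for $P'$. As $|\out(T)|=2$, we have type {\sc Wr}.
\end{proof}

\section{Bundles and closures}\label{sect:closure}

In this section block systems are allowed to be trivial, and actions need not be faithful.

\begin{defi}
Let $G$ act transitively on $\Omega$.
\begin{enumerate}
\item[(i)] A \textbf{bundle} is a $G$-set $Y$ with a $G$-equivariant map onto a block system of $\Omega$. For $u\in\Omega$, the fiber over the block containing $u$ is denoted by $Y_u$.
\item[(ii)] The \textbf{structure group} of $Y$ is the group induced on a fiber by its setwise stabilizer.
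\item[(iii)] Given a finite family $\mathcal Y$ of bundles, let $\hOm$ be the disjoint union of $\Omega$ and the members of $\mathcal Y$. For $u,v\in\Omega$, possibly equal, the \textbf{cell} $[u,v]$ consists of $u$, $v$ and the points of those fibers $Y_u$, with $Y\in\mathcal Y$, for which $Y_u=Y_v$.
\item[(iv)] The \textbf{closure} $\ov G$ of $G$ with respect to $\mathcal Y$ is the set of permutations of $\hOm$ that agree on each cell with some element of $G$.
\end{enumerate}
\end{defi}

If $\mathcal Y$ is empty, then $\ov G$ is the 2-closure of $G^\Omega$. In general, $g\in\ov G$ maps $[u,v]$ onto $[u^g,v^g]$. Hence $\ov G$ is a group. It preserves $\Omega$, the block systems of $G$, and each bundle with its projection, and it has the same structure groups as $G$. If $X\leq\ov G$ is transitive on $\Omega$, then $\ov X\leq\ov G$.

Fix an admissible number $n$. Let $\sigma$ be the set of prime divisors $p$ of $n$ with $\gcd(p-1,n)=1$, and let $\tau$ be the set of the other prime divisors of $n$. By (F2),
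\begin{equation}\label{tau}
\mbox{if $q\in\tau$ and $r$ is a prime divisor of $n$, then $q\nmid r-1$.}
\end{equation}
A bundle is \textbf{tame} if its structure group $M$ is soluble and $\gcd(|M|,n)$ is either $1$ or a prime in $\sigma$. A tame bundle remains tame for every transitive subgroup of $\ov G$.

For the rest of the section, suppose that $|\Omega|$ divides $n$, that the bundles in $\mathcal Y$ are tame, and that $N$ is a normal $r$-subgroup of $G$, for some prime $r$, with $N^\Omega\neq1$. The $N$-orbits on $\Omega$ have size $r$. Let $\Sigma$ be the set of these orbits, so that $r\nmid|\Sigma|$. We call $\mathcal Y$ \textbf{adapted} to $N$ if every bundle lies over a system of $N$-invariant blocks, and $N$ acts trivially on every bundle whose structure group has order coprime to $r$.

\begin{lemma}\label{adapt}
There is a family $\mathcal Y'$ of tame bundles adapted to $N$, and a homomorphism from the closure of $G$ with respect to $\mathcal Y'$ to its closure with respect to $\mathcal Y$ that preserves the action on $\Omega$.
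\end{lemma}
\begin{proof}
Let $Y\in\mathcal Y$ lie over $\mathcal D$, with structure group $M$. Let $\mathcal D/N$ be the block system obtained by merging the blocks in each $N$-orbit on $\mathcal D$. These orbits have size $1$ or $r$.

If $r$ divides $|M|$, regard $Y$ as a bundle over $\mathcal D/N$. The new structure group embeds in $M\wre\AGL_1(r)$, so the bundle is still tame, because $r\in\sigma$. The cells can only grow, and so the closure can only shrink.

If $r$ does not divide $|M|$, replace $Y$ by the set $Y/N$ of $N$-orbits, a bundle over $\mathcal D/N$. The stabilizer in $N$ of a fiber of $Y$ fixes it pointwise. Hence $Y/N$ has structure group $M$, and $Y$ is the fiber product of $Y/N$ and $\mathcal D$ over $\mathcal D/N$. Thus the new closure acts on $Y$. If one of its elements agrees with $h\in G$ on $u$ and on $(Y/N)_u$, then it agrees with $h$ on $Y_u$. This gives the required homomorphism.
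\end{proof}

Suppose that $\mathcal Y$ is adapted to $N$. For $x\in\Sigma$ we may write $Y_x$ for $Y_u$ with $u\in x$. For $x,y\in\Sigma$, let $Y_{xy}$ be the union of the fibers $Y_x$ with $Y\in\mathcal Y$ and $Y_x=Y_y$. Write $x\sim y$ if $N$ has the same kernel on $x$ as on $y$. The $\sim$-classes, which we simply call \textbf{classes}, are blocks of $\Sigma$. For a class $c$, let $V_c\cong C_r$ be the group induced by $N$ on the union of the members of $c$; we let it fix all other points. The use of this relation to enlarge a group inside its 2-closure is due to Dobson~\cite{dob95}. The next lemma shows that tame bundles do not tie different classes together.

\begin{lemma}\label{indep}
Let $\mathcal Y$ be adapted to $N$ and let $x\not\sim y$. Then the pointwise stabilizer $N_0$ of $Y_{xy}$ in $N$ is transitive on $x\times y$. Further, if $r\in\tau$, then $V=\prod_cV_c$ is contained in $\ov G$.
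\end{lemma}
\begin{proof}
If $r\in\tau$, then $N$ acts trivially on all the bundles. It induces $C_r\times C_r$ on $x\cup y$, and both statements follow.

Let $r\in\sigma$, and suppose that $N_0$ is intransitive on $x\times y$. Let $\Delta\subseteq\Sigma$ be the connected component containing $x$ of the digraph with arc set $(x,y)^G$. This is the smallest block containing $x$ and $y$. Its stabilizer $G_\Delta$ therefore fixes each fiber in $Y_{xy}$ and normalizes $N_0$. Let $E$ and $E_0$ be the groups induced by $N$ and $N_0$ on the union of the members of $\Delta$. If $N_0$ is trivial on one member of $\Delta$, then $E_0=1$. Otherwise $N_0$ has the same kernel on $x$ as on $y$, and so, by connectivity, on all members of $\Delta$. Thus $|E_0|\leq r$.

Consider the action of $G_\Delta$ on $E$ by conjugation. The action on $E/E_0$ is determined by the action on those fibers in $Y_{xy}$ on which $N$ is nontrivial, and their structure groups have order coprime to $n/r$. The group induced on $E_0$ has order dividing $r-1$, which is coprime to $n$. The automorphisms that are trivial on both $E/E_0$ and $E_0$ form an $r$-group. Hence $G_\Delta$ induces on $E$ a group of order coprime to $n/r$. This group permutes transitively the kernels of $E$ on the members of $\Delta$, and the number of these kernels divides $|\Delta|$, which divides $n/r$. So there is only one kernel, contrary to $x\not\sim y$.
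\end{proof}

\section{Examples of non-Cayley vertex-transitive graphs}\label{sect:examples}

Here we show that no square-free member of (F1)--(F6) is a Cayley number. For (F1) this is known; see~\cite{ap,mp96}. In each of the following examples, the member under consideration is assumed to be square-free.

\begin{exem}[Family (F6); compare~\cite{ls05}]\label{ex6}
Let $X$ be a group as in (F6). As $|X|$ is even, $X$ is not 2-homogeneous. Let $\Gamma$ be a graph whose edge set is an $X$-orbit on 2-subsets. Then $\aut(\Gamma)$ is simply primitive. If $\Gamma$ were a Cayley graph, then by Theorem~\ref{ls} and Lemma~\ref{incl}, $X$ would be a collineation group of a projective space of dimension at least $2$, acting on pairs of points. But the pairs on a line form a nontrivial block for such a group.
\end{exem}

\begin{exem}[Family (F2)]
This family appears in~\cite{milp,hip}; we give a short uniform proof. Let $a\in\F_q^*$ have order $p$ and let $\omega\in\F_r^*$ have order $q$. Define a graph on $\Z_p\times\F_q\times\F_r$ by joining $(i,x,y)$ to the vertices
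$$
(i',x,y')\mbox{ with }i'\neq i,\qquad (i,x',y)\mbox{ with }x'\neq x,\qquad (i,x,y\pm\omega^{a^ix}).
$$
The maps that send $(i,x,y)$ to $(i,x,y+1)$, to $(i,x+1,\omega^{a^i}y)$ and to $(i+1,a^{-1}x,y)$ generate a transitive group of automorphisms.

Edges of the three kinds lie in $(p-2)r+4$, $q-2$ and $(p-1)r$ triangles, respectively. These numbers are distinct, so an automorphism preserves each kind. It therefore has the form $(i,x,y)\mapsto(i',x',f_i(y))$, where $i'$ depends only on $i$ and $x'$ only on $x$. The edges of the third kind show that $f_i$ is affine, with slope $\pm\omega^{a^{i'}x'-a^ix}$ for every $x$. As $q$ is odd, $a^{i'}x'-a^ix$ is independent of $x$. Hence the group induced on the pairs $(i,x)$ is the Frobenius group of order $pq$ formed by the maps $(i,x)\mapsto(i+j,a^{-j}x+b)$.

A regular subgroup $R$ would map onto this group, with a kernel $C$ of order $r$ that acts by translations on the last coordinate. The derived subgroup $R'$ centralizes $C$. However, $R'$ contains an element inducing $(i,x)\mapsto(i,x+1)$, and for this element $f_0$ has slope $\pm\omega\neq1$. So the graph is not a Cayley graph.
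\end{exem}

\begin{exem}[Families (F3) and (F4)]
We use known covers of complete graphs; see~\cite[Section~12.5]{bcn} and~\cite{tsi}. Let $T$ be $\PSL_2(k)$ or $\Sz(k)$. Let $M=U\rtimes C$ be a Borel subgroup, of index $m=k+1$ or $m=k^2+1$, respectively. Let $\Omega$ be the set of cosets of the subgroup $H\geq U$ of index $r$ in $M$. Two distinct conjugates of $U$ generate $T$, so the only nontrivial block system of $T$ on $\Omega$ consists of $m$ blocks of size $r$.

For $\Sz(k)$, let $\Gamma$ have edge set $\{H,Hw\}^T$, where $w$ is an involution inverting $C$. For $\PSL_2(k)$, identify the natural module with $\F_{k^2}$, and $\Omega$ with $\F_{k^2}^*/Z$, where $Z=(\F_k^*)^r$. Choose $\delta\in\F_{k^2}^*$ of 2-power order with $\delta^k=-\delta$. Join $uZ$ to $vZ$ if the value $\delta(uv^k-u^kv)$ of the invariant alternating form lies in $Z$. In both cases $\Gamma$ is $T$-invariant, and the edges between any two blocks form a perfect matching. Since its components are blocks, $\Gamma$ is connected.

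Suppose that $A=\aut(\Gamma)$ has a regular subgroup $R$. If $A$ were primitive, then $|\Omega|$ would be odd by Theorem~\ref{ls}. Then $k$ would be even, which Lemma~\ref{incl} and Table~\ref{tab} do not allow. Thus $A$ permutes the $m$ blocks. By connectivity, the kernel $K$ of this action is semiregular, so $|K|$ divides $r$. Since $m$ is square-free, a subgroup of $S_m$ containing $T$ has socle $T$ or $A_m$~\cite{lps87}. Suppose that $\soc(A/K)=A_m\neq T$. Then $m\geq8$, and since $r$ is odd, the last term of the derived series of $A$ is isomorphic to $A_m$. It contains $T$, so it is transitive on $\Omega$. This is impossible, as $A_{m-1}$ has no subgroup of index $r<m-1$. Therefore $T=(T\times K)'$ is normal in $A$.

The image $\ov R$ of $R$ in $A/K\leq\aut(T)$ has square-free order and is transitive on the $m$ blocks. An almost simple group with socle $\Sz(k)$ is not a product of two core-free subgroups~\cite[Theorem~B]{lps90}. Hence $T=\PSL_2(k)$, and $A$ lies in the normalizer $\GamL_2(k)/Z$ of $T$ in $\sym(\Omega)$.

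Write $k=\ell^f$ with $\ell$ prime. As $k+1$ is square-free, Zsigmondy's theorem gives a primitive prime divisor $s$ of $\ell^{2f}-1$. This prime divides $k+1$ but not $|\out(T)|$, so it divides $|\ov R\cap T|$. By Dickson's list, $\ov R\cap T$ is cyclic or dihedral, and so $\ov R$ normalizes a subgroup of $T$ of order $s$. After conjugating by an element of $T$, we may assume that $R\leq\GamL_1(k^2)/Z$. Suppose that $u\mapsto au^\theta$, with $\theta\in\aut(\F_{k^2})$, preserves $\Gamma$. Then $a^{k+1}\delta/\delta^\theta\in Z$. Since $r\nmid2(k+1)$, it follows that $a$ is an $r$-th power in $\F_{k^2}^*$. Hence $R$ fixes the proper subset $(\F_{k^2}^*)^r/Z$ of $\Omega$, a contradiction.
\end{exem}

\begin{exem}[Family (F5)]
Let $T=\PSL_2(p)$, and let $M$ be the centralizer of an involution, a dihedral group of order $p+1$. Let $H$ have index $r$ in $M$. Then $4$ divides $|H|$, and $n=|T:H|=rp(p-1)/2$.

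If $|H|=4$ or $|H|=8$, then $S_4$ is a maximal subgroup of index $n/3$ in $\PGL_2(p)$ or in $T$, respectively. Thus $n/3$ lies in (F6) unless $r=3$. If $r=3$, then $n=165$ is a multiple of $15$, or $n=759$ is the degree of $M_{24}$ on octads. In all these cases Example~\ref{ex6} applies.

So let $|H|\geq12$. Then $p>11$, and $M$ is the only subgroup strictly between $H$ and $T$. The unique nontrivial block system on the cosets of $H$ has one block $F_z$ for each involution $z$, and $C_T(z)$ induces the dihedral group of order $2r$ on $F_z$. An involution $z'\neq z$ commuting with $z$ fixes exactly one point $u(z,z')$ of $F_z$. Let $\Gamma$ be the $T$-invariant graph with edges $\{u(z,z'),u(z',z)\}$.

Suppose that $A=\aut(\Gamma)$ has a regular subgroup. By Theorem~\ref{ls} and Lemma~\ref{incl}, $A$ is imprimitive, and so it permutes the blocks $F_z$. It does so faithfully, because two blocks are joined by at most one edge. This action is simply primitive, since it preserves the commuting relation, and a Borel subgroup of $T$ is regular in it. By Lemma~\ref{incl}, $\soc(A)=T$. But a subgroup of $\PGL_2(p)$ of order divisible by $p$ contains $T$ or has order dividing $p(p-1)$. Hence $A$ has no subgroup of order $n$, a contradiction.
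\end{exem}

\section{The proof of Theorem~\ref{regular}}\label{sect:regular}

Fix an admissible $n$ and keep the notation of Section~\ref{sect:closure}. Call a group \textbf{standard} if it has the form $A\rtimes Z$, where $A$ is an abelian $\tau$-group and $Z$ is a cyclic $\sigma$-group. Subgroups and quotients of standard groups are standard. The following is the statement that we prove by induction.

\begin{teor}\label{standard}
Let $G$ act transitively on a set $\Omega$ whose size divides $n$. Then the closure of $G$ with respect to any finite family $\mathcal Y$ of tame bundles contains a standard subgroup that is transitive on $\Omega$.
\end{teor}
\begin{proof}
For a group $X$, let $\mu(X)$ be the product of the orders of its nonabelian composition factors. We use induction on the triple $(|\Omega|,\mu(G^\Omega),|G^\Omega|)$, ordered lexicographically. Note that this triple does not involve $\mathcal Y$. We may assume that $|\Omega|>1$. Let $S$ be a minimal normal subgroup of $G^\Omega$.

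\medskip
\noindent\textbf{Case 1: $\boldsymbol S$ is an elementary abelian $\boldsymbol r$-group.}
Let $N$ be a Sylow $r$-subgroup of the preimage of $S$. By the Frattini argument, $N_G(N)^\Omega=G^\Omega$, so we may assume that $N$ is normal in $G$. By Lemma~\ref{adapt} we may assume that $\mathcal Y$ is adapted to $N$. We identify $G$ with its image in $\sym(\hOm)$, and define $\Sigma$, $Y_{xy}$, $\sim$, $V_c$ and $V$ as in Section~\ref{sect:closure}.

We first construct a new action by an averaging argument in the manner of Gasch\"utz. For a class $c$, the group of tuples $(v_x)_{x\in c}$ with $v_x\in V_c$ acts regularly on $\prod_{x\in c}x$. Let $B_c$ be the set of orbits of the subgroup formed by the tuples whose entries have trivial product. Since $r\nmid|c|$, the diagonal action of $V_c$ on $B_c$ is regular. The union $B$ of the sets $B_c$ is a bundle over the system of classes, with structure group in $\AGL_1(r)$.

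For $x\in c$, let $\Psi_x$ be the set of the $r$ bijections $B_c\to x$ that commute with $V_c$. The group $VG$ acts on the union of the $\Psi_x$ by the rule
\begin{equation}\label{eval}
\psi^g(b^g)=\psi(b)^g.
\end{equation}
This action depends only on the action on $\Omega$, and both $V$ and $N$ act trivially. The stabilizer $G_x$ normalizes the regular action of $V_c$ on $\Psi_x$ by composition. So it acts on $\Psi_x$ as a subgroup of $\AGL_1(r)$, and it is transitive or has a fixed point. Hence $G$ has an orbit $\Omega'$ on $\bigcup_x\Psi_x$ of size $|\Omega|$ or $|\Omega|/r$. The group $G^{\Omega'}$ is a proper quotient of $G^\Omega$, so the new action has a smaller triple. By means of the map $\Omega'\to\Sigma$, we regard $B$ and the members of $\mathcal Y$ as bundles for $\Omega'$.

\medskip
\noindent{\em Claim 1.} The group $\ov G$ contains a standard $r'$-subgroup $R$ that is transitive on $\Sigma$ and permutes the groups $V_c$ by conjugation.

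\medskip
\noindent{\em Proof of Claim 1.}
If $r\in\sigma$, then $B$ is tame. In this case set $H=G$ and $\mathcal Y'=\mathcal Y\cup\{B\}$.

If $r\in\tau$, then $VG\leq\ov G$ by Lemma~\ref{indep}. Choose one point in each $B_c$, and let $H$ be the stabilizer in $VG$ of the set of chosen points. Then $VG=VH$, so $H$ and $G$ induce the same group on $\Omega'$ and on the members of $\mathcal Y$. With the chosen point as origin, $B_c$ is a 1-dimensional space over $\F_r$, and $H$ acts on these spaces by linear maps. For each prime $q\mid r-1$, let $B^q_c$ be the set of orbits of the Hall $q'$-subgroup of $\F_r^*$ on $B_c\setminus\{0\}$. The structure group of the $H$-bundle $B^q=\bigcup_cB_c^q$ is a $q$-group, so $B^q$ is tame by \eqref{tau}. Let $\mathcal Y'$ consist of $\mathcal Y$ and these bundles. The natural map $B_c\setminus\{0\}\to\prod_qB^q_c$ is a bijection. Hence the closure of $H$ with respect to $\mathcal Y'$ acts on $B$, and agreement on all the $B_c^q$ implies agreement on $B_c$.

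In both cases, apply the induction hypothesis to $H$, $\Omega'$ and $\mathcal Y'$, and let $R$ be a Hall $r'$-subgroup of the resulting standard group. Then $R$ is transitive on $\Sigma$. Every point of $\Omega$ has the form $\psi(b)$ with $\psi\in\Omega'$, and we use \eqref{eval} to define an action of $R$ on $\Omega$. To see that this is well defined, suppose that $\psi(b)=\psi'(b')$. Then $\psi$ and $\psi'$ lie over the same member of $\Sigma$, so each $g\in R$ agrees with a single element of $H$ on $\psi$, $\psi'$, $b$ and $b'$. Replace $R$ by its image in $\sym(\hOm)$.

Let $g\in R$ and $x,y\in\Sigma$, and consider a cell $[\psi,\psi']$ with $\psi$ over $x$ and $\psi'$ over $y$. We obtain $h\in H$ such that $x^g=x^h$, $y^g=y^h$, and $g$ agrees with $h$ on $Y_{xy}$. If $x$ and $y$ lie in the same class $c$, then $g$ and $h$ also agree on $B_c$, and hence on all the points of $x\cup y$. This shows that $V_c^g=V_{c^g}$. If $x\not\sim y$, then by Lemma~\ref{indep} we can multiply $h$ by an element of $N$ so that it agrees with $g$ on $Y_{xy}$ and on any given $u\in x$ and $v\in y$. Since $H\leq\ov G$, we conclude that $R\leq\ov G$. This proves Claim 1.

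\medskip
Write $R=A\rtimes Z$, and suppose first that $r\in\tau$. By \eqref{tau}, the stabilizer of a class $c$ in $A$ centralizes $V_c$. Multiplying the distinct $A$-conjugates of an element of $V_c$, we see that $C_V(A)$ projects onto $V_c$. Hence $(C_V(A)\times A)\rtimes Z$ is a transitive standard subgroup of $\ov G$. If $r\in\sigma$, then the next claim provides the transitive standard subgroup $R\times\langle z\rangle$.

\medskip
\noindent{\em Claim 2.} If $r\in\sigma$, then $\ov G$ contains an $r$-element $z$ that commutes with $R$ and acts as an $r$-cycle on each member of $\Sigma$.

\medskip
\noindent{\em Proof of Claim 2.}
Fix $x\in\Sigma$, with class $c$, and choose $e\in N$ acting nontrivially on $x$. For each $g\in R$, let $z$ act on $(x\cup Y_{xx})^g$ as $g^{-1}eg$. These sets cover $\hOm$, and we must check that the definition is consistent. An element of $R$ that stabilizes $x$ acts on it as an element of $\AGL_1(r)$, and so trivially, because $|R|$ is coprime to $r(r-1)$. An element of $R$ that stabilizes a fiber $Y_x$ commutes with $e$ on $Y_x$: either $e$ is trivial on $Y$, or the structure group of $Y$ has order coprime to $n/r$ and hence to $|R|$. Thus $z$ is a well-defined $r$-element commuting with $R$.

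If $y=x^g\in c$ with $g\in R$, then $g$ normalizes $V_c$, and so it centralizes $V_c$. Hence $z$ agrees with $e$ on $x\cup y\cup Y_{xy}$. If $y\notin c$, then $z$ fixes $x$ and $y$ setwise and agrees with $e$ on $Y_{xy}$, so Lemma~\ref{indep} applies. Therefore $z$ agrees with an element of $N$ on every cell $[u,v]$ with $u\in x$. Conjugating by $R\leq\ov G$ deals with the other cells. This proves Claim 2.

\medskip
\noindent\textbf{Case 2: $\boldsymbol{S=T_1\times\cdots\times T_l}$, where the $\boldsymbol{T_i}$ are isomorphic to a nonabelian simple group $\boldsymbol T$.}
It is enough to find a transitive subgroup $X$ of $\ov G^{\,\Omega}$ with $\mu(X)<\mu(G^\Omega)$, since the induction hypothesis then applies to the preimage of $X$ in $\ov G$.

Suppose that a point $u$ is moved by two factors, say $T_1$ and $T_2$. The orbit of $u$ under the subnormal subgroup $T_1\times T_2$ has length dividing $n$. This length is $|T_1:(T_1)_u|\,|T_2:J|$, where $J$ is the projection of $(T_1\times T_2)_u$ to $T_2$. Now $J$ normalizes $(T_2)_u$, which is proper, and is nontrivial because $|T|$ is not square-free. Hence $J\neq T_2$, contrary to Lemma~\ref{prim}. So the supports $\Omega_i$ of the $T_i$ partition $\Omega$. The actions of the $T_i$ on their nontrivial orbits are all permutationally isomorphic, of some degree $m$, and we consider the three types of Lemma~\ref{types}.

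\medskip
\noindent\textbf{$\boldsymbol T$ has type S{\scriptsize Y}:}
Let $X$ be the normalizer in $G^\Omega$ of a Sylow subgroup of $S$ for the relevant prime. Then $XS=G^\Omega$, and $X\cap S$ is a proper subgroup of $S$ with the same orbits as $S$. So $X$ is as required.

\medskip
In the other two types, for $u\in\Omega_i$, the group $(T_i)_u$ lies in a unique maximal subgroup $M(u)$ of $T_i$. Call the fibers of the map $u\mapsto M(u)$ \textbf{levels}. They form a block system for $G$.

\medskip
\noindent{\em Claim 3.} Suppose that $\theta\in\sym(\Omega)$ agrees with some element of $S$ on each level and on each pair of points. Then $\theta\in\ov G^{\,\Omega}$.

\medskip
\noindent{\em Proof of Claim 3.}
If $u$ and $v$ lie in different levels, then $S_u$ and $S_v$ generate $S$, and so a block containing $u$ and $v$ is $S$-invariant. Hence each bundle lies either over $S$-invariant blocks or over blocks contained in levels. Let $N$ be the last term of the derived series of the preimage of $S$ in $G$. Then $N^\Omega=S$. As $N$ is perfect and the structure groups are soluble, $N$ acts trivially on the bundles of the first kind.

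Let $\theta$ act trivially on these bundles. For each level $\Lambda$, choose $e_\Lambda\in N$ agreeing with $\theta$ on $\Lambda$, and let $\theta$ act as $e_\Lambda$ on all the fibers over blocks contained in $\Lambda$. This extends $\theta$ to a permutation of $\hOm$. If $u,v\in\Lambda$, then $\theta$ agrees with $e_\Lambda$ on $[u,v]$. If $u$ and $v$ lie in different levels, then $[u,v]$ meets only bundles of the first kind, so an element of $N$ that agrees with $\theta$ on $u$ and $v$ does so on $[u,v]$. This proves Claim 3.

\medskip
\noindent\textbf{$\boldsymbol T$ has type W{\scriptsize R}:}
The stabilizer of $\Omega_i$ is transitive on the $T_i$-orbits in $\Omega_i$. So the number of inequivalent actions among these orbits divides $n/m$, and by the definition of the type it equals $1$. Thus $T_i$ is transitive on the levels in $\Omega_i$; let $t$ be their number. Moreover, for any $S$-orbits $F$ and $F'$, the group $S$ is transitive on the pairs in $F\times F'$ whose entries lie in different levels.

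Choose one level in each $\Omega_i$, let $\Omega_0$ be their union, and let $G_0$ be the stabilizer of $\Omega_0$ in $G^\Omega$. Then $G_0S=G^\Omega$ and $G_0\cap S<S$, so $\mu(G_0)<\mu(G^\Omega)$. Also $G_0$ is transitive on $\Omega_0$. Choose $s_a\in S$, for $a\in\Z_t$, such that the sets $\Omega_0^{s_a}$ partition $\Omega$. Let $(g,b)\in G_0\times\Z_t$ act on $\Omega$ by
$$
u^{s_a}\mapsto u^{gs_{a+b}}\qquad(u\in\Omega_0,\ a\in\Z_t).
$$
This permutation, followed by $g^{-1}$, agrees on $\Omega_0^{s_a}$ with $s_a^{-1}gs_{a+b}g^{-1}\in S$. In particular, the product fixes each $S$-orbit and permutes the levels, and so it satisfies the hypothesis of Claim 3. We take $X=(G_0\times\Z_t)^\Omega$.

\medskip
\noindent\textbf{$\boldsymbol T$ has type V{\scriptsize E}:}
Write $T_i=\PSL(W_i)$. Each $T_i$-orbit in $\Omega_i$ is a quotient of $W_i\setminus\{0\}$ or $W_i^*\setminus\{0\}$ by a group of scalars, and the identification is unique up to a scalar. Hence $\GL(W_i)$ acts canonically on $\Omega_i$. Let $L_i$ be the induced group, and set $L=\prod_iL_i$. Every isomorphism $T_i\to T_j$ is induced by a semilinear bijection from $W_i$ to $W_j$ or $W_j^*$. Therefore $G^\Omega$ normalizes $L$, and it maps images of Singer subgroups to images of Singer subgroups.

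A level consists of the points lying over one 1-space of $W_i$ or of $W_i^*$. Since $\dim W_i\geq3$, the groups $\GL(W_i)$ and $\SL(W_i)$ have the same orbits on ordered pairs from $W_i\cup W_i^*$. So $L\leq\ov G^{\,\Omega}$, by Claim 3.

Let $C=\prod_iC_i$, where $C_i$ is the image in $L_i$ of a Singer subgroup of $\GL(W_i)$, and let $X$ be the normalizer of $C$ in $LG^\Omega$. Singer subgroups are conjugate, so $XL=LG^\Omega$. Since $C$ has the same orbits as $S$ and $L$, the group $X$ is transitive. Finally, $L/S$ is abelian and $S\not\leq X$, so $\mu(X\cap L)<|S|$, while $\mu(XL/L)\leq\mu(G^\Omega)/|S|$. Hence $\mu(X)<\mu(G^\Omega)$, and the induction is complete.
\end{proof}

It remains to pass from a standard group to a regular one.

\begin{proof}[Proof of Theorem~\ref{regular}]
Let $G$ have degree $n$. We may replace $G$ by any transitive subgroup of $G^{(2)}$. So, by Theorem~\ref{standard} with no bundles, we may assume that $G=A\rtimes Z$ is standard. Write $n=st$, where $s$ and $t$ are the products of the primes in $\sigma$ and in $\tau$. Then $A$ has $s$ orbits of size $t$, and $Z$ induces a regular cyclic group on them.

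For $r\in\tau$, form the classes $c$ and the groups $V_c$ for the Sylow $r$-subgroup $A_r$ of $A$. We now view a class as a subset of $\Omega$. It is a union of $A$-orbits, since $A$ is abelian. The groups $V_c$, for all $r$ and $c$, generate an abelian $\tau$-group that is normalized by $Z$, and this group lies in $G^{(2)}$ by Lemma~\ref{indep}. Hence we may assume that $A_r=\prod_cV_c$ for every $r\in\tau$.

Next we reduce to the case $|Z|=s$. Let $q\in\sigma$, let $z$ generate the Sylow $q$-subgroup of $Z$, and write $Z=\langle z\rangle\times Z_1$. Set $w=z^q$. Then $w$ fixes each $A$-orbit setwise, and it has a fixed point in each, because $q\nmid t$. The normal subgroup $AZ_1\langle w\rangle$ has $q$ orbits $\Lambda_0,\ldots,\Lambda_{q-1}$, which $z$ permutes cyclically. Let $w_0$ act as $w$ on $\Lambda_0$ and trivially elsewhere.

If a class $c$ for a prime $r$ meets two of the $\Lambda_i$, then its stabilizer in $Z$ contains $z$. By (F1), $q^2\nmid r-1$, and so $w$ centralizes $V_c$. Every other class lies in a single $\Lambda_i$. It follows that $w_0$ normalizes each $V_c$.

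Let $u\in\Lambda_0$, and write $u=u_0^a$, where $a\in A$ and $u_0^w=u_0$. Then $u^w=u^b$, where $b=a^{-1}a^w\in A$. The component of $b$ in $V_c$ is trivial whenever $c$ meets two of the $\Lambda_i$. Hence the product of the components with $c\subseteq\Lambda_0$ maps $u$ to $u^w$ and fixes every point outside $\Lambda_0$. This shows that $w_0\in G^{(2)}$.

The element $z'=w_0^{-1}z$ has order $q$, commutes with $Z_1$, normalizes $A$, and permutes the $A$-orbits as $z$ does. We may therefore replace $z$ by $z'$. Doing this for each $q\in\sigma$, we obtain $|Z|=s$.

Finally, let $r\in\tau$ and let $c$ be a class for $r$. As $|Z|$ is square-free, $Z=Z_c\times K$, where $K$ is regular on the classes for $r$. So $P_r=C_{A_r}(K)$ has order $r$, has no fixed points, and is normalized by $Z$. The group $\bigl(\prod_{r\in\tau}P_r\bigr)\rtimes Z$ is transitive and has order $n$, and hence it is regular.
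\end{proof}

\section{The proofs of Theorem~\ref{main} and Corollaries~\ref{cor1} and~\ref{cor2}}\label{sect:final}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{cor1}]
For numbers that are not square-free, Theorem~\ref{main} is the result of McKay and Praeger~\cite{mp96}. Let $n$ be square-free. If $n$ is admissible, then statement (3) of Corollary~\ref{cor1} holds by Theorem~\ref{regular}. Clearly (3) implies (2), and (2) implies (1). If (1) holds, then every divisor of $n$ is a Cayley number, and so $n$ is admissible by Section~\ref{sect:examples}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
We follow the method of~\cite{erd}. Put $L=\log\log x$ and fix $\varepsilon\in(0,1/4)$. The letters $p$, $q$, $r$ denote primes. We use three standard estimates. First, by inclusion--exclusion and Mertens' theorem, if $y\leq L$ and $y\to\infty$, then $(e^{-\gamma}+o(1))x/\log y$ of the integers up to $x$ have no prime divisor up to $y$. Second, uniformly in $m$ (see~\cite{pom}),
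\begin{equation}\label{progression}
\sum_{q\leq x,\ q\equiv1\ (\mathrm{mod}\ m)}\frac1q=\frac{L+O(\log 2m)}{\varphi(m)}.
\end{equation}
Third, by Brun's sieve~\cite{hr}, if $\mathcal P$ is a set of primes up to $x$, then the number of integers up to $x$ with no divisor in $\mathcal P$ is $O(x\exp(-\sum_{q\in\mathcal P}1/q))$.

For the upper bound, set $y=L^{1/2-\varepsilon}$. An admissible number that is divisible by a prime $p\leq y$ has no prime divisor congruent to $1$ modulo $p^2$. So there are $O(xy\exp(-L^{2\varepsilon}))$ such numbers up to $x$. There are $O(\sqrt x)$ Cayley numbers up to $x$ that are not admissible. Hence the number $C(x)$ of Cayley numbers up to $x$ satisfies
$$
C(x)\leq\Bigl(\frac{e^{-\gamma}}{1/2-\varepsilon}+o(1)\Bigr)\frac x{\log L}.
$$

For the lower bound, set $y=L^{1/2+\varepsilon}$, and consider the integers up to $x$ with no prime divisor up to $y$. Of these, $O(x/y)$ are not square-free. By \eqref{progression}, the number of them with a divisor in (F1) or (F2) is at most a constant times
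$$
x\sum_{p>y}\frac1p\Bigl(\frac{L+\log p}{p^2}+\sum_{q\equiv1\ (\mathrm{mod}\ p)}\frac{L+\log q}{q^2}\Bigr)=O\Bigl(\frac{xL}{y^2}\Bigr)=O(xL^{-2\varepsilon}).
$$

Let $\mathcal E$ consist of the numbers $2^f+1$, the numbers $\binom p2$ with $p\geq3$, and the odd members of (F6). Cameron, Neumann and Teague~\cite{cnt} proved that the number of $m\leq t$ for which there is a primitive group of degree $m$ other than $A_m$ and $S_m$ is $2\pi(t)+O(\sqrt t)$. The main term comes from the degrees $p$ and $p+1$. Since the members of (F6) are composite, $\mathcal E$ has $O(\sqrt t)$ members up to $t$. If one of our integers has a divisor in (F3)--(F6), then, being odd, it has a divisor in $\mathcal E$, and this divisor exceeds $y$. By partial summation, there are $O(x/\sqrt y)$ such integers. All these error terms are $o(x/\log L)$, and so Theorem~\ref{main} gives
$$
C(x)\geq\Bigl(\frac{e^{-\gamma}}{1/2+\varepsilon}+o(1)\Bigr)\frac x{\log L}.
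$$
Letting $\varepsilon\to0$ completes the proof.
\end{proof}

\begin{thebibliography}{MMM00}

\bibitem[AP82]{ap} B. Alspach and T. D. Parsons, A construction for vertex-transitive graphs, \emph{Canad. J. Math.} 34 (1982), 307--318.

\bibitem[BCN89]{bcn} A. E. Brouwer, A. M. Cohen and A. Neumaier, \emph{Distance-regular graphs}, Springer, 1989.

\bibitem[Cam99]{cam} P. J. Cameron, \emph{Permutation groups}, Cambridge University Press, 1999.

\bibitem[CNT82]{cnt} P. J. Cameron, P. M. Neumann and D. N. Teague, On the degrees of primitive permutation groups, \emph{Math. Z.} 180 (1982), 141--149.

\bibitem[DaS19]{ds} P. H. P. Daldegan and C. Schneider, Transitive characteristically simple subgroups of finite quasiprimitive permutation groups, arXiv preprint, 2019.

\bibitem[Dob95]{dob95} E. Dobson, Isomorphism problem for Cayley graphs of $\Z_p^3$, \emph{Discrete Math.} 147 (1995), 87--94.

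\bibitem[Dob00]{dob00} E. Dobson, On solvable groups and circulant graphs, \emph{European J. Combin.} 21 (2000), 881--885.

\bibitem[Dob08]{dob08} E. Dobson, On solvable groups and Cayley graphs, \emph{J. Combin. Theory Ser. B} 98 (2008), 1193--1214.

\bibitem[DoS17]{dobsp} T. Dobson and P. Spiga, Cayley numbers with arbitrarily many distinct prime factors, \emph{J. Combin. Theory Ser. B} 122 (2017), 301--310.

\bibitem[Erd48]{erd} P. Erd\H os, Some asymptotic formulas in number theory, \emph{J. Indian Math. Soc.} 12 (1948), 75--78.

\bibitem[GP00]{gp} G. Gamble and C. E. Praeger, Vertex-primitive groups and graphs of order twice the product of two distinct odd primes, \emph{J. Group Theory} 3 (2000), 247--269.

\bibitem[HR74]{hr} H. Halberstam and H.-E. Richert, \emph{Sieve methods}, Academic Press, 1974.

\bibitem[HIP98]{hip} A. Hassani, M. A. Iranmanesh and C. E. Praeger, On vertex-imprimitive graphs of order a product of three distinct odd primes, \emph{J. Combin. Math. Combin. Comput.} 28 (1998), 187--213.

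\bibitem[Hup67]{hup} B. Huppert, \emph{Endliche Gruppen I}, Springer, 1967.

\bibitem[IP01]{ip} M. A. Iranmanesh and C. E. Praeger, On non-Cayley vertex-transitive graphs of order a product of three primes, \emph{J. Combin. Theory Ser. B} 81 (2001), 1--19.

\bibitem[Li03]{li} C. H. Li, The finite primitive permutation groups containing an abelian regular subgroup, \emph{Proc. London Math. Soc.} 87 (2003), 725--747.

\bibitem[LS03]{ls03} C. H. Li and \'A. Seress, The primitive permutation groups of squarefree degree, \emph{Bull. London Math. Soc.} 35 (2003), 635--644.

\bibitem[LS05]{ls05} C. H. Li and \'A. Seress, On vertex-transitive non-Cayley graphs of square-free order, \emph{Des. Codes Cryptogr.} 34 (2005), 265--281.

\bibitem[LPS87]{lps87} M. W. Liebeck, C. E. Praeger and J. Saxl, A classification of the maximal subgroups of the finite alternating and symmetric groups, \emph{J. Algebra} 111 (1987), 365--383.

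\bibitem[LPS90]{lps90} M. W. Liebeck, C. E. Praeger and J. Saxl, The maximal factorizations of the finite simple groups and their automorphism groups, \emph{Mem. Amer. Math. Soc.} 86 (1990), no.~432.

\bibitem[LPS10]{lps10} M. W. Liebeck, C. E. Praeger and J. Saxl, Regular subgroups of primitive permutation groups, \emph{Mem. Amer. Math. Soc.} 203 (2010), no.~952.

\bibitem[Mar83]{mar83} D. Maru\v si\v c, Cayley properties of vertex symmetric graphs, \emph{Ars Combin.} 16B (1983), 297--302.

\bibitem[Mar85]{mar85} D. Maru\v si\v c, Vertex transitive graphs and digraphs of order $p^k$, \emph{Ann. Discrete Math.} 27 (1985), 115--128.

\bibitem[MS94]{ms} D. Maru\v si\v c and R. Scapellato, Classifying vertex-transitive graphs whose order is a product of two primes, \emph{Combinatorica} 14 (1994), 187--201.

\bibitem[McP94]{mp94} B. D. McKay and C. E. Praeger, Vertex-transitive graphs which are not Cayley graphs, I, \emph{J. Austral. Math. Soc. Ser. A} 56 (1994), 53--63.

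\bibitem[McP96]{mp96} B. D. McKay and C. E. Praeger, Vertex-transitive graphs that are not Cayley graphs, II, \emph{J. Graph Theory} 22 (1996), 321--334.

\bibitem[MiP94]{milp} A. A. Miller and C. E. Praeger, Non-Cayley vertex-transitive graphs of order twice the product of two odd primes, \emph{J. Algebraic Combin.} 3 (1994), 77--111.

\bibitem[Pom77]{pom} C. Pomerance, On the distribution of amicable numbers, \emph{J. Reine Angew. Math.} 293/294 (1977), 217--222.

\bibitem[Ser98]{ser} \'A. Seress, On vertex-transitive, non-Cayley graphs of order $pqr$, \emph{Discrete Math.} 182 (1998), 279--292.

\bibitem[SX26]{sx} N. Su and B. Xia, Almost all vertex-transitive graphs and digraphs are Cayley, arXiv:2611.23641.

\bibitem[Tsi15]{tsi} L. Yu. Tsiovkina, Two new infinite families of arc-transitive antipodal distance-regular graphs of diameter three with $\lambda=\mu$ related to groups $\Sz(q)$ and ${}^2G_2(q)$, \emph{J. Algebraic Combin.} 41 (2015), 1079--1087.

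\bibitem[Xu08]{xu} M.-Y. Xu, A note on permutation groups and their regular subgroups, \emph{J. Aust. Math. Soc.} 85 (2008), 283--287.

\end{thebibliography}

\end{document}
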